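\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\GG}{\mathcal G}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Leaders and Rare Orderings in Prime Number Races\\ with Any Number of Contestants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ reduced residue classes modulo $q$, we study how often their prime counting functions appear in a prescribed order. We assume the generalized Riemann hypothesis and the linear independence hypothesis, and we allow every $n\le\ph(q)$. We prove that each class leads the race with logarithmic density $(1+o(1))/n$. This was known for $n\le\ph(q)^{1/32}$. For the first $k$ places we obtain an asymptotic formula with an explicit bias, and for the leading value we obtain a Gumbel law. For complete orderings we determine the largest and the smallest density up to a factor $e^{O(n)}$, and we find a phase transition at $n\asymp\sqrt{\ph(q)\log q}$. When all $\ph(q)$ classes compete, the most frequent ordering has density $(\ph(q)!)^{-1+o(1)}$ and the rarest has density $(\ph(q)!)^{-3/2+o(1)}$.

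\medskip\noindent
\emph{MSC:} Primary 11N13; secondary 11M26, 60F10, 60G70.

\noindent
\emph{Keywords:} Shanks--R\'enyi race, extreme values, high-dimensional central limit theorem, phase transition.
\end{abstract}

\section{Introduction}

Let $a_1,\dots,a_n$ be distinct reduced residue classes modulo $q$, and let $\pi(x;q,a)$ be the number of primes $p\le x$ with $p\equiv a\pmod q$. For $1\le k\le n$, denote by $\delta_k=\delta_k(q;a_1,\dots,a_n)$ the logarithmic density of the set of $x\ge2$ such that
\begin{equation}\label{race}
\pi(x;q,a_1)>\dots>\pi(x;q,a_k)>\max_{k<j\le n}\pi(x;q,a_j).
\end{equation}
Thus $\delta_1$ measures how often $a_1$ leads, and $\delta_n$ measures how often one complete ordering occurs. The problem of Shanks and R\'enyi concerns the complete race, in which $n=\ph(q)$. Rubinstein and Sarnak \cite{RS} showed that these densities exist and are positive, and that $\delta_n\to1/n!$ when $n$ is fixed and $q\to\infty$. They assumed the generalized Riemann hypothesis (GRH) and the hypothesis (LI) that the nonnegative ordinates of the zeros of the $L$-functions modulo $q$ are linearly independent over $\mathbb Q$. All results on races in this paper assume both. Feuerverger and Martin \cite{FeM} asked what happens when $n$ grows with $q$. Later work has gone in two directions.

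For complete orderings, Lamzouri \cite{L12} proved that $\delta_n\sim1/n!$ if $n=o(\sqrt{\log q})$, and that $\delta_n\ll_\varepsilon q^{-1+\varepsilon}$ if $\log q\le n\le\ph(q)$. Harper and Lamzouri \cite{HL} extended the asymptotic formula to $n=o(\log q/(\log\log q)^4)$. Ford, Harper and Lamzouri \cite{FHL} showed that it fails once $n/\log q\to\infty$: for suitable classes, $n!\,\delta_n$ is then very small or very large. These results do not give the size of $\delta_n$ for large $n$. For the complete race we know of no earlier estimate for the order of $\log\delta_n$ that covers every ordering.

For the leader, Harper and Lamzouri \cite{HL} proved that
\begin{equation}\label{HLleader}
\delta_1=\frac1n\Big(1+O\Big(\frac{n^4}{\ph(q)^{1/8}}+\frac1{(n\log q)^{12/25}}\Big)\Big),\qquad 2\le n\le\ph(q)^{1/32}.
\end{equation}
They also showed that for fixed $k\ge2$ the first $k$ places can be biased when $n$ is a small power of $q$. To our knowledge \eqref{HLleader} has the widest range known, and it leaves open whether the lead is shared fairly in larger races. Recent papers on races, such as \cite{BHU,Hay}, treat other aspects, including the location of the first sign change and races of prime ideals.

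In this paper we answer two questions for all $2\le n\le\ph(q)$.
\begin{itemize}
\item Does every contestant lead with density $(1+o(1))/n$? The answer is yes. For each fixed $k\ge2$ we also find the exact asymptotic bias of the first $k$ places.
\item How large and how small can $\delta_n$ be? We determine both extremes up to a factor $e^{O(n)}$. The natural guess $\log\delta_n\sim-n\log n$ holds for all choices of classes exactly when $n\le q^{1/2+o(1)}$.
\end{itemize}

Our approach to the first question comes from the work of Jiang and Pham \cite{JP} on the largest sample correlation coefficient. They replace a sum of independent vectors by a Gaussian field with non-constant mean, using a central limit theorem for rectangles whose error grows only logarithmically with the dimension. They then analyze the field by normal comparison and Lipschitz concentration. In a race, the independent vectors are indexed by the characters modulo $q$. The new difficulty is that the central limit theorem has an additive error near $q^{-1/6}$, while the probabilities we seek can be as small as $q^{-k}$. We remove it by applying the theorem after an exponential change of measure, which lifts the means of the first $k$ contestants to the level of the maximum. For the second question we compare densities in place of distribution functions, and we locate the point at which the Gaussian comparison breaks down.

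Section~\ref{main} states and discusses the results. Section~\ref{apps} applies them to the complete race, and Section~\ref{remarks} collects some remarks. The proofs are in Section~\ref{proofs}.

\section{Main results and discussion}\label{main}

\subsection{Notation}
We assume GRH and LI, and that $q$ is sufficiently large. Write $\ph=\ph(q)$, let $\GG$ be the group of reduced classes, and let $q_\chi$ be the conductor of a character $\chi$ modulo $q$. The positive constants $c,C$ and the implied constants are absolute or depend only on $k$. The norm $\|\cdot\|$ is Euclidean, and $\Phi$ is the standard normal distribution function. A vector $w\in\RR^n$ is identified with the function on $\GG$ that equals $w_i$ at $a_i$ and vanishes elsewhere. We put $\hat w(\chi)=\sum_aw(a)\chi(a)$, so that $\sum_\chi|\hat w(\chi)|^2=\ph\|w\|^2$.

Let $\gamma_\chi$ run over the ordinates of the nontrivial zeros of $L(\cdot,\chi)$, and set $\alpha_\gamma=(\frac14+\gamma^2)^{-1/2}$. By \cite{RS} (see also \cite{FeM,HL}), the vector of error terms
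\[
E(x;q,a)=\frac{\log x}{\sqrt x}\big(\ph\,\pi(x;q,a)-\pi(x)\big),\qquad a\in\GG,
\]
has a limiting logarithmic distribution, namely the law of
\begin{equation}\label{model}
X(a)=\mu(a)+\sum_{\chi\ne\chi_0}2\Re\big(\chi(a)Z_\chi\big),\qquad Z_\chi=\sum_{\gamma_\chi>0}\alpha_{\gamma_\chi}U_{\gamma_\chi}.
\end{equation}
Here the $U_\gamma$ are independent and uniform on the unit circle, and $\mu(a)=-\sum\chi(a)$, summed over the real nonprincipal characters. There are $q^{o(1)}$ such characters. Ties have probability zero, and $\delta_k$ is the probability of \eqref{race} with $X(a_i)$ in place of $\pi(x;q,a_i)$. All the $X(a)$ have the same variance $\sigma^2$, and $\sigma^2\sim\ph\log q$; see \cite{FiM,HL}. We write $r(a,b)$ for the correlation of $X(a)$ and $X(b)$, and $r_{ij}=r(a_i,a_j)$.

\subsection{The leader and the first $k$ places}

\begin{thm}\label{leader}
Fix $k\ge1$. The following hold uniformly for $k<n\le\ph(q)$ and all distinct $a_1,\dots,a_n\in\GG$.

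(i) If $k=1$, then
\[
\delta_1=\frac1n\Big(1+O\Big(\frac{(\log(n\log q))^{C}}{n+\log q}+\frac1{q^{1/7}}\Big)\Big).
\]

(ii) If $k\ge2$, then
\[
\delta_k=\frac{(n-k)!}{n!}\exp\Big(2\log n\sum_{1\le i<j\le k}r_{ij}\Big)\Big(1+O\Big(\frac{(\log\log q)^C}{\log q}\Big)\Big).
\]
\end{thm}

Part (i) removes the restriction on $n$ in \eqref{HLleader} and also reduces the error term. In part (ii) we have $r_{ij}\ll1/\log q$ by Lemma~\ref{corr}, so the exponential factor lies between two positive constants. It tends to $1$ if $n=q^{o(1)}$.

The formula has a simple explanation. Each of the first $k$ contestants is about $\sqrt{2\log n}$ standard deviations above its mean. At that height a correlation $r_{ij}$ multiplies the joint density by about $e^{2r_{ij}\log n}$. The other contestants matter only through their maximum, and too few of them are noticeably correlated to affect it. The next result describes this maximum.

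\begin{thm}\label{gumbel}
Let $q\to\infty$ and $n\to\infty$ with $n\le\ph(q)$, and fix $z\in\RR$. Uniformly in the classes, the logarithmic density of the set of $x$ with
\[
\frac{\sqrt{2\log n}}{\sigma}\max_{i\le n}E(x;q,a_i)-2\log n+\frac12\log(4\pi\log n)\le z
\]
tends to $\exp(-e^{-z})$.
\end{thm}

\subsection{Complete orderings}
Define
\[
s=\frac n{\sqrt{\ph(q)\log q}}\qquad\text{and}\qquad h=\frac{\log(2+s)}{2+s}.
\]

\begin{thm}\label{order}
There are absolute constants $c,C>0$ such that the following hold for $2\le n\le\ph(q)$.

(i) For all distinct $a_1,\dots,a_n\in\GG$,
\[
\frac{(ch)^n}{n!}\le\delta_n(q;a_1,\dots,a_n)\le\frac{C^n}{n!}.
\]

(ii) Both bounds are attained up to a factor $e^{O(n)}$. Some choice of classes has $\delta_n\ge1/n!$, and some choice has $\delta_n\le(Ch)^n/n!$.
\end{thm}

Theorem~\ref{order} exhibits a phase transition at $s\asymp1$.
\begin{itemize}
\item If $n=O(\sqrt{\ph\log q})$, every ordering has density $e^{O(n)}/n!$. This fails as soon as $s\to\infty$.
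\item If $n=q^{\theta+o(1)}$ with $\frac12\le\theta\le1$, the rarest ordering has density $(n!)^{-2+1/(2\theta)+o(1)}$.
\item If $n=\ph$, the rarest ordering has density $\dfrac{e^{O(\ph)}}{\ph!}\Big(\dfrac{(\log q)^3}{\ph}\Big)^{\ph/2}=(\ph!)^{-3/2+o(1)}$.
\end{itemize}

The reason is that a structured ordering may be visible to only about $\ph/n$ characters. The variables $Z_\chi$ have much lighter tails than a Gaussian beyond the level $\log q$. Together these characters can therefore separate the contestants by little more than $(\ph/n)\log q\approx\sigma/s$. If $s$ is large, the ordering can occur only when the contestants are packed into a window much shorter than $\sigma$. This costs a factor of order $h$ for each contestant.

\section{Applications}\label{apps}
In this section $n=\ph(q)$.

\medskip\noindent\emph{Application 1: the runner-up.}
Let $q$ be prime and $a\ne b$. Let $m,m'$ be the least positive residues of $ab^{-1}$ and $ba^{-1}$, and let $\Lambda$ be the von Mangoldt function. By Theorem~\ref{leader}(ii) and Lemma~\ref{corr}, the density with which $a$ is first and $b$ is second is
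\[
\frac{1+o(1)}{q^2}\exp\Big(-2\Big[\one_{\{b=-a\}}\log2+\frac{\Lambda(m)}m+\frac{\Lambda(m')}{m'}\Big]\Big).
\]
So when $a$ leads, the class $2a$ comes second half as often as a typical class does, and the class $-a$ a quarter as often.

\medskip\noindent\emph{Application 2: Chebyshev's bias in its strongest form.}
Let $q$ be prime. Consider the event that every quadratic nonresidue is ahead of every residue. For exchangeable contestants it would have density $2^{-q+o(q)}$, and Chebyshev's bias suggests a larger value. In fact its density is far smaller, namely
\[
e^{O(q)}\Big(\frac{(\log q)^3}{q}\Big)^{q/2}.
\]
Indeed, the event consists of $((\ph/2)!)^2$ orderings. Each has density $e^{O(\ph)}h^\ph/\ph!$, by Theorem~\ref{order}(i) and by Lemma~\ref{rare} with $-w$ equal to the Legendre symbol.

\medskip\noindent\emph{Application 3: the largest surplus of primes.}
By Theorem~\ref{gumbel}, outside a set of $x$ whose logarithmic density tends to $0$ as $q\to\infty$,
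\[
\max_{a\in\GG}\pi(x;q,a)-\frac{\pi(x)}{\ph(q)}=(1+o(1))\sqrt{\frac{2x}{\ph(q)}}\,\frac{\log q}{\log x}.
\]

\section{Concluding remarks}\label{remarks}
The lead in a prime number race is asymptotically fair however many classes compete. The next few places carry a bounded bias, and complete orderings change their behavior near $n=\sqrt{\ph\log q}$. Some questions remain.

1. The exponent $1/7$ in Theorem~\ref{leader} comes from the general central limit theorem that we quote, and we do not expect it to be optimal. Chebyshev's bias shifts the normalized means by only $q^{-1/2+o(1)}$.

2. Theorem~\ref{order} does not identify the factor $e^{O(n)}$. In particular it says nothing new about when $\delta_n\sim1/n!$.

3. We keep $k$ fixed in Theorem~\ref{leader}. It would be interesting to follow $\delta_k$ as $k$ grows to $n$, and to see where the factor $h$ first appears.

\section{Proof of main results}\label{proofs}
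We first collect the arithmetic and Gaussian tools. We then prove Theorems~\ref{leader} and~\ref{gumbel} by a change of measure and normal comparison. Theorem~\ref{order} follows from upper and lower bounds for the density of $X$.

The Riemann--von Mangoldt formula \cite[Chapter 14]{MV} gives an absolute $T_0\ge2$ such that, for every $\chi$,
\begin{gather}
\#\{\gamma_\chi\in(T,2T]\}\ge\tfrac1{10}T\log(q_\chi T)\qquad(T\ge T_0),\label{count}\\
\sum_{0<\gamma_\chi\le T}\alpha_{\gamma_\chi}\ll\log(qT)\log T,\qquad
\sum_{\gamma_\chi>T}\alpha_{\gamma_\chi}^2\ll\frac{\log(qT)}T\qquad(T\ge2).\label{sums}
\end{gather}
In particular, $V(\chi):=\sum_{\gamma_\chi}\alpha_{\gamma_\chi}^2\ll\log q$, where the sum is over ordinates of both signs.

\subsection{Proof of Theorems \ref{leader} and \ref{gumbel}}
The first lemma follows from the calculations in \cite{FiM,L13}. We include the short deduction.

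\begin{lemma}\label{corr}
For $a\ne b$ we have $r(a,b)\ll1/\log q$. For every $a$ we have $\sum_{b\ne a}|r(a,b)|\ll1$. If $q$ is prime, then with $m,m'$ as in Application 1,
\[
\sigma^2r(a,b)=-\ph\Big[\one_{\{b=-a\}}\log2+\frac{\Lambda(m)}m+\frac{\Lambda(m')}{m'}\Big]+O(\log^2q).
\]
\end{lemma}

\begin{proof}
By \eqref{model}, $\sigma^2r(a,b)=B(ab^{-1})$, where $B(u)=\sum_{\chi\ne\chi_0}\chi(u)V(\chi)$. Let $\chi^*$ be the primitive character inducing $\chi$, and let $\gamma_0$ be Euler's constant. For $\chi\ne\chi_0$ and $u\ne1$ we have, by \cite[Section 3]{FiM},
\[
V(\chi)=\log\frac{q_\chi}{2\pi}-\gamma_0-\chi(-1)\log2+2\Re\frac{L'}L(1,\chi^*),\qquad
\sum_\chi\chi(u)\log q_\chi=-\ph\,\frac{\Lambda(d)}{\ph(d)},
\]
where $d=q/(q,u-1)$. Under GRH, $\frac{L'}L(1,\chi^*)=-\sum_{m\le q^4}\chi^*(m)\Lambda(m)/m+O(1/q)$. Let $q^{(p)}$ be the largest divisor of $q$ prime to $p$. Then $\chi^*(p)\ne0$ exactly when $q_\chi\mid q^{(p)}$. Orthogonality gives, for $u\ne1$,
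\[
B(u)=-\ph\frac{\Lambda(d)}{\ph(d)}-\ph\,\one_{\{u=-1\}}\log2-\sum_{m=p^e\le q^4}\frac{\Lambda(m)}m\,\ph(q^{(p)})\sum_\pm\one_{\{m\equiv u^{\pm1}\ (q^{(p)})\}}+O(\log q).
\]
Among the terms with $p\nmid q$, those with $m>q$ contribute $O(\log^2q)$, and there are at most two others. The terms with $p\mid q$ contribute $O(\ph)$, since $\ph(q^{(p)})\le\ph/(p-1)$, and they contribute $O(1)$ if $q$ is prime. This proves the first and third assertions.

The displayed main terms are all nonpositive, so $B(u)\le C\log q$ for $u\ne1$. Since $\sum_uB(u)=0$ and $B(1)=\sigma^2$, we get $\sum_{u\ne1}|B(u)|\le\sigma^2+2C\ph\log q\ll\sigma^2$.
\end{proof}

We quote three results. Part (a) is a case of \cite[Proposition 2.1]{CCK}. Part (b) combines \cite[Proposition 2.1]{CCKK} with Nazarov's inequality \cite[Lemma A.1]{CCK}. Part (c) follows from \cite[Theorem 4.2.1]{LLR}. Inequalities between vectors are coordinatewise.

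\begin{lemma}\label{tools}
(a) Let $S=m^{-1/2}(\xi_1+\dots+\xi_m)$, where the $\xi_i\in\RR^d$ are independent and centered, and $\EE\exp(|\xi_{ij}|/K)\le2$ for all $i,j$. Suppose that each coordinate of $S$ has variance at least $1/2$, and let $S'$ be centered Gaussian with the same covariance. Then
\[
\sup_y|\PP(S\le y)-\PP(S'\le y)|\ll_K\big(m^{-1}\log^7(2dm)\big)^{1/6}.
\]

(b) Let $S',S''$ be Gaussian vectors in $\RR^d$ with all variances at least $1/2$. If their means and covariances differ entrywise by at most $\Delta\le1$, then
\[
\sup_y|\PP(S'\le y)-\PP(S''\le y)|\ll\Delta^{1/2}\log(2d).
\]

(c) If $N_1,\dots,N_d$ are jointly normal and standard, with correlations $|\rho_{ij}|\le1/2$, then
\[
\Big|\PP(N_j\le u_j\text{ for all }j)-\prod_j\Phi(u_j)\Big|\ll\sum_{i<j}|\rho_{ij}|\exp\Big(-\frac{u_i^2+u_j^2}{2(1+|\rho_{ij}|)}\Big).
\]
\end{lemma}

Put $Y=(X(a_i)/\sigma)_{i\le n}$, and let $N$ be a centered Gaussian vector with covariance $(r_{ij})$. The next lemma is the central estimate. Its second part uses Cram\'er's change of measure.

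\begin{lemma}\label{clt}
Let $\mathcal P\subset\RR^n$ be defined by at most $n$ inequalities, each of the form $y_i>y_j$ $(i\ne j)$, $y_i>u$ or $y_i\le u$. Put $D=|\PP(Y\in\mathcal P)-\PP(N\in\mathcal P)|$.

(i) We have $D\ll q^{-4/25}$.

(ii) If $1\le t\le2\sqrt{\log q}$ and $y_1,\dots,y_k\ge t$ on $\mathcal P$, then $D\ll e^{-kt^2/2}q^{-4/25}$.
\end{lemma}

\begin{proof}
Let $\lambda(y)=y_1+\dots+y_k$. For $W=Y$ or $N$, put $M_W=\EE e^{t\lambda(W)}$, and let $\tilde\PP$ be the measure with density $e^{t\lambda(W)}/M_W$. In case (ii) we have $\lambda\ge kt$ on $\mathcal P$, so
\begin{equation}\label{tilt}
\PP(W\in\mathcal P)=M_We^{-kt^2}\int_0^\infty e^{-v}\,\tilde\PP\big(W\in\mathcal P,\ \lambda(W)\le kt+v/t\big)\,dv.
\end{equation}
Lemma~\ref{corr} gives $M_N\asymp e^{kt^2/2}$. Under $\tilde\PP$, the vector $N$ is Gaussian with covariance $(r_{ij})$ and means $t\sum_{i\le k}r_{ij}$.

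Under $\tilde\PP$ the variables $U_\gamma$ remain independent. The contribution $\zeta\in\RR^n$ of one ordinate $\gamma$ to $Y$ is centered under $\PP$, and its coordinates are bounded by $\varepsilon_\gamma=2\alpha_\gamma/\sigma\le4/\sigma$. Taylor's formula gives
\begin{gather*}
\log\EE e^{t\lambda(\zeta)}=\tfrac12t^2\,\EE\lambda(\zeta)^2+O(t^3\varepsilon_\gamma^3),\qquad
\tilde\EE\zeta_j=t\,\EE[\zeta_j\lambda(\zeta)]+O(t^2\varepsilon_\gamma^3),\\
\widetilde{\operatorname{Cov}}(\zeta_i,\zeta_j)=\EE\zeta_i\zeta_j+O(t\varepsilon_\gamma^3).
\end{gather*}
We have $\sum\varepsilon_\gamma^2=2$, hence $\sum\varepsilon_\gamma^3\ll1/\sigma$. Also $|\mu(a)|/\sigma\le q^{-1/2+o(1)}$. It follows that $M_Y=M_N(1+O(q^{-2/5}))$, and that the tilted means and covariances of $Y$ and $N$ differ by $O(q^{-2/5})$.

The event in \eqref{tilt} is a rectangle in $d\le n+1$ linear forms of $W$. Each form has $O(1)$ nonzero coefficients, all equal to $\pm1$, and has variance at least $1-o(1)$ by Lemma~\ref{corr}. The forms have continuous laws, so strictness of the inequalities is irrelevant. Group the terms of \eqref{model} by character. After centering under $\tilde\PP$, the vector of forms is a sum of $\ph-1$ independent vectors. By Hoeffding's lemma, their coordinates are sub-Gaussian with variance proxy $O(V(\chi)/\sigma^2)=O(1/\ph)$. So Lemma~\ref{tools}(a) applies with $m=\ph-1$ and $K=O(1)$. Together with Lemma~\ref{tools}(b), it shows that the tilted probabilities for $Y$ and $N$ differ by
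\[
O\big(\ph^{-1/6}(\log q)^{7/6}+q^{-1/5}\log q\big)=O(q^{-4/25}),
\]
uniformly in $v$. Now (ii) follows from \eqref{tilt}. The same comparison with no change of measure gives (i).
\end{proof}

From now on let $\ell=\log(n\log q)$, so that $\log\log q\le\ell\ll\log q$. We say that $n$ is \emph{large} if $n\ge e\ell^5$, and \emph{small} otherwise. For large $n$ put
\[
t=\sqrt{2\log(n/\ell^5)}.
\]
We need a bound for the lower tail of the maximum that is much smaller than the error in Lemma~\ref{clt}(i).

\begin{lemma}\label{lower}
Let $n$ be large, and let $W$ be $Y$, $N$ or a standard normal vector in $\RR^n$. Then $\PP(\max_{j>k}W_j\le t)\le e^{-\ell^2}$.
\end{lemma}

\begin{proof}
Write $U_\gamma=\exp(2\pi i\Phi(g_\gamma))$ with independent standard normal $g_\gamma$. By orthogonality of characters and the Cauchy--Schwarz inequality, a change $\Delta g$ produces a change $\Delta Y$ with
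\[
\|\Delta Y\|^2\le\frac{4\ph}{\sigma^2}\sum_\chi|\Delta Z_\chi|^2\ll\frac{\ph\max_\chi V(\chi)}{\sigma^2}\|\Delta g\|^2\ll\|\Delta g\|^2.
\]
The covariance matrix of $N$ has norm $O(1)$ by Lemma~\ref{corr}. Hence in each case
\[
F=\Big(\sum_{j>k}(W_j-t)_+^2\Big)^{1/2}
\]
is an $O(1)$-Lipschitz function of independent standard normals. Gaussian concentration gives $\operatorname{Var}F\ll1$ and $\PP(F=0)\le\exp(-c(\EE F)^2)$. (For $Y$, apply it to finitely many zeros and pass to the limit.)

We have $\PP(W_j>t+1/t)\gg e^{-t^2/2}/t$. For $W=Y$ this follows from Lemma~\ref{clt}(ii), applied to the single coordinate $j$. Therefore $\EE F^2\gg nt^{-3}e^{-t^2/2}\gg\ell^{7/2}$. So $(\EE F)^2\gg\ell^{7/2}$, and the lemma follows.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{leader}.}
Let $\mathcal E=\{y:y_1>\dots>y_k>\max_{j>k}y_j\}$, so that $\delta_k=\PP(Y\in\mathcal E)$.

\medskip\emph{Step 1: Gaussian approximation with a relative error.}
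If $n$ is small, apply Lemma~\ref{clt}(i) to $\mathcal E$. If $n$ is large, apply Lemma~\ref{clt}(ii) to $\mathcal E\cap\{y_k>t\}$, and bound the rest of $\mathcal E$ by Lemma~\ref{lower}. Since $e^{-t^2/2}=\ell^5/n$, in both cases
\begin{equation}\label{step1}
\delta_k=\PP(N\in\mathcal E)+O\big(n^{-k}q^{-1/7}+(n\log q)^{-k-1}\big).
\end{equation}

\emph{Step 2: Conditioning on the first $k$ coordinates.}
Conditioning followed by normal comparison is also used in \cite{HL}. Let $T=\sqrt{2(k+1)\ell}$. For small $n$ put $t=-T$. Define
\[
\mathcal D=\{x\in\RR^k:T\ge x_1>\dots>x_k>t\}.
\]
By the Gaussian tail bound and Lemma~\ref{lower}, the part of $\{N\in\mathcal E\}$ on which $(N_1,\dots,N_k)\notin\mathcal D$ has probability $O((n\log q)^{-k-1})$. The same is true for a standard normal vector. On $\mathcal D$ we have $e^{-x_k^2/2}\ll\ell^5/n$.

Put $\kappa=\min(1,n/\log q)$, and $\rho_j=\sum_{i\le k}|r_{ij}|$ for $j>k$. Lemma~\ref{corr} gives
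\[
\rho_j\ll\frac1{\log q},\qquad\sum_{j>k}\rho_j\ll\kappa,\qquad\sum_{j\ne l}|r_{jl}|\ll n\kappa.
\]
Condition on $(N_1,\dots,N_k)=x\in\mathcal D$. The other coordinates then have means $O(\rho_jT)$ and covariances $r_{jl}+O(\rho_j\rho_l)$. After standardizing them, the event $\{\max_{j>k}N_j<x_k\}$ becomes $\{N_j'<u_j\text{ for all }j>k\}$, where $u_j=x_k+O(\rho_jT)$. The new correlations are $O(1/\log q)$, and their absolute values sum to $O(n\kappa)$.

Since $T^2\ll\log q$, every $u$ between $x_k$ and $u_j$ satisfies $u^2=x_k^2+O(1)$. Lemma~\ref{tools}(c) and the mean value theorem therefore give
\begin{equation}\label{cond}
\Big|\PP\Big(\max_{j>k}N_j<x_k\,\Big|\,x\Big)-\Phi(x_k)^{n-k}\Big|
\ll n\kappa\,\frac{\ell^{10}}{n^2}+\kappa T\,\frac{\ell^5}n\ll\frac{\ell^{10}}{n+\log q}.
\end{equation}

\emph{Step 3: Integration.}
The density $p$ of $(N_1,\dots,N_k)$ equals $\Phi'$ if $k=1$. For $k\ge2$, inverting the covariance matrix shows that on $\mathcal D$,
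\begin{equation}\label{dens}
p(x)=\prod_{i\le k}\Phi'(x_i)\cdot\exp\Big(\sum_{i<j\le k}r_{ij}x_ix_j+O\Big(\frac1{\log q}\Big)\Big).
\end{equation}
The exponent is bounded on $\mathcal D$, so $\int_{\mathcal D}p\ll(\ell^5/n)^k$. By \eqref{step1} and \eqref{cond},
\[
\delta_k=\int_{\mathcal D}p(x)\Phi(x_k)^{n-k}\,dx+O\Big(n^{-k}\Big(\frac{\ell^{5k+10}}{n+\log q}+q^{-1/7}\Big)\Big).
\]
Let $M=(M_1,\dots,M_k)$ list the $k$ largest of $n$ independent standard normals in decreasing order. Its density is $\frac{n!}{(n-k)!}\Phi(x_k)^{n-k}\prod_i\Phi'(x_i)$ on $\{x_1>\dots>x_k\}$. By Step 2, $\PP(M\notin\mathcal D)\ll1/(n\log q)$. For $k=1$ this proves (i).

For $k\ge2$ we use the standard estimate $\|M_i-\sqrt{2\log n}\|_{L^2}\ll\log\log(3n)/\sqrt{\log n}$. It gives $\EE|M_iM_j-2\log n|\ll\log\log q$. Hence replacing $x_ix_j$ by $2\log n$ in \eqref{dens} changes the integral by $O(n^{-k}\log\log q/\log q)$. Finally, $\ell^C/(n+\log q)\ll(\log\log q)^C/\log q$. This proves (ii). \hfill$\square$

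\medskip\noindent\textbf{Proof of Theorem \ref{gumbel}.}
Let $u=(2\log n-\frac12\log(4\pi\log n)+z)/\sqrt{2\log n}$. By Lemmas~\ref{clt}(i), \ref{corr} and \ref{tools}(c), the density in question is
\[
\PP\big(\max_iY_i\le u\big)=\Phi(u)^n+O\big(q^{-4/25}+ne^{-u^2}\big).
\]
Here $ne^{-u^2}\ll_z(\log n)/n$ and $\Phi(u)^n\to\exp(-e^{-z})$. \hfill$\square$

\subsection{Proof of Theorem \ref{order}}
We add to \eqref{model} an independent term $2\Re Z_{\chi_0}$, built in the same way from the positive ordinates of $\zeta$. This shifts all contestants equally and does not change their order. The estimates \eqref{count} and \eqref{sums} hold for $\chi_0$ with $q_{\chi_0}=1$. We keep the meaning of $\sigma$, and we now write $X,\mu\in\RR^n$ for the vectors indexed by $a_1,\dots,a_n$. Thus $\delta_n=\PP(X\in\mathcal C)$, where $\mathcal C=\{y_1>\dots>y_n\}$.

Call $\chi$ \emph{exceptional} if $q_\chi\le q^{1/10}$. There are at most $q^{1/5}$ exceptional characters.

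We shall use one tail bound several times. Let $W=(\sum_\chi2\Re(\chi(a_i)z_\chi))_{i\le n}$, where the $z_\chi$ are independent. Suppose each $z_\chi$ is a sum of independent, centered, bounded variables, the squares of whose bounds add up to $O(\log q)$. Hoeffding's lemma and a $\frac12$-net of the unit sphere give
\begin{equation}\label{sg}
\EE e^{\langle\xi,W\rangle}\le e^{C\sigma^2\|\xi\|^2},\qquad\PP(\|W\|\ge\lambda)\le5^ne^{-c\lambda^2/\sigma^2}.
\end{equation}

The next lemma bounds the density of a linear image by the Brascamp--Lieb inequality, a method that goes back to Ball \cite{Ball}; compare \cite{RV}. We use Ball's form of the inequality. If the $e_j\in\RR^n$ are unit vectors, $c_j>0$ and $\sum c_je_je_j^{\mathsf T}=I$, then for nonnegative functions $F_j$,
\begin{equation}\label{BL}
\int_{\RR^n}\prod_jF_j(\langle\xi,e_j\rangle)^{c_j}\,d\xi\le\prod_j\Big(\int_\RR F_j\Big)^{c_j}.
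\end{equation}
For each $\chi$, split the positive ordinates alternately into two families. This gives $X=\mu+X^{(1)}+X^{(2)}$ with independent summands.

\begin{lemma}\label{upper}
The vector $X$ has a density $f$. Let $y\in\RR^n$, and let $\mathcal S$ be a Borel set such that $z+z'=y-\mu$ implies $z\in\mathcal S$ or $z'\in\mathcal S$. Then
\begin{equation}\label{split}
f(y)\le(C/\sigma)^n\big[\PP(X^{(1)}\in\mathcal S)+\PP(X^{(2)}\in\mathcal S)\big].
\end{equation}
In particular,
\begin{equation}\label{gaussup}
f(y)\le(C/\sigma)^n\exp(-c\|y\|^2/\sigma^2).
\end{equation}
\end{lemma}

\begin{proof}
The characteristic function of $X^{(i)}$ is $\prod_\chi\prod_\gamma J_0(2\alpha_\gamma|\hat\xi(\chi)|)$, where $\gamma$ runs over the $i$-th family for $\chi$. The Bessel function satisfies $|J_0|\le1$, and $|J_0(x)|\le e^{-x^2/4}$ for $|x|\le1$. Put $u=|\hat\xi(\chi)|$ and keep only the ordinates in $(T,2T]$, where $T=T_0\max(1,u)$. By \eqref{count}, the factor belonging to $\chi$ has modulus at most
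\[
\exp\big(-c\,l_\chi\min(u^2,u)\big),\qquad l_\chi=\log(2q_\chi).
\]
After halving $c$, this is at most the product of the same expressions with $u=|\Re\hat\xi(\chi)|$ and $u=|\Im\hat\xi(\chi)|$.

Let $b_j$ run over the nonzero vectors among $(\Re\chi(a_i))_{i\le n}$ and $(\Im\chi(a_i))_{i\le n}$. Then $\sum_jb_jb_j^{\mathsf T}=\ph I$. Apply \eqref{BL} with
\[
e_j=\frac{b_j}{\|b_j\|},\qquad c_j=\frac{\|b_j\|^2}\ph,\qquad F_j(x)=\exp\Big(-c\,l_\chi\ph\min\Big(x^2,\frac{|x|}{\|b_j\|}\Big)\Big),
\]
where $\chi$ is the character that gives $b_j$. Since $\|b_j\|\le\sqrt\ph$, we have $\int F_j\ll(l_\chi\ph)^{-1/2}$. The weights $c_j$ of each character add up to $n/\ph$. By Fourier inversion, $X^{(i)}$ has a density $f_i$ with
\[
\|f_i\|_\infty\le C^n\prod_\chi(l_\chi\ph)^{-n/(2\ph)}\le(C'/\sigma)^n.
\]
The last step uses $l_\chi\gg\log q$ for all but $q^{1/5}$ characters.

Now $f(y)=\int f_1(z)f_2(y-\mu-z)\,dz$, which gives \eqref{split}. For \eqref{gaussup}, take $\mathcal S=\{\|z\|\ge\|y-\mu\|/2\}$, and use \eqref{sg} and $\|\mu\|^2\le n\sigma^2$.
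\end{proof}

\begin{lemma}\label{rare}
Let $s\ge2$. Suppose that $w\in[-1,1]^n$ satisfies
\[
w_1\ge\dots\ge w_n,\qquad\sum_iw_i=0,\qquad\sum_i|w_i|\ge\frac n6,\qquad\sum_\chi|\hat w(\chi)|\le2\ph.
\]
Then $\delta_n(q;a_1,\dots,a_n)\le(Ch)^n/n!$.
\end{lemma}

\begin{proof}
We estimate $\langle w,X^{(i)}\rangle$ by separating low and high zeros, as in Montgomery's work \cite{Mo} on large deviations. By \eqref{sums}, the ordinates $\gamma\le s^2$ contribute at most $C\ph\log q\log s\ll\sigma^2\log s$ in absolute value. The others contribute a sub-Gaussian variable with variance proxy
\[
\ll\frac{\log q}{s^2}\sum_\chi|\hat w(\chi)|^2\le\frac{n\ph\log q}{s^2}\ll\frac{\sigma^4}n.
\]
Also $|\langle w,\mu\rangle|\le2\ph$.

Let $y\in\mathcal C$. Put $W_i=w_1+\dots+w_i$ and
\[
v=\frac{\langle w,y\rangle}{\sigma^2}=\frac1{\sigma^2}\sum_{i<n}W_i(y_i-y_{i+1})\ge0.
\]
Applying \eqref{split} with $\mathcal S=\{|\langle w,z\rangle|\ge|\langle w,y-\mu\rangle|/2\}$ gives
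\[
f(y)\le(C/\sigma)^n\exp\big(-cn(v-C\log s)_+^2\big).
\]
For $K\ge1$ we have $(v-K)_+^2\ge v/(2K)-1$. Taking the geometric mean with \eqref{gaussup}, we obtain
\[
f(y)\le(C/\sigma)^n\exp\Big(-\frac{cy_n^2}{\sigma^2}-\frac{cn}{\sigma^2\log s}\sum_{i<n}W_i(y_i-y_{i+1})\Big).
\]
The sequence $W_i$ is concave, vanishes at $i=0$ and $i=n$, and has maximum at least $n/12$. Hence $W_i\ge\min(i,n-i)/12$ and $\prod_{i<n}W_i\ge(cn)^{n-1}$. Integrating over $y_n$ and the gaps $y_i-y_{i+1}>0$ gives
\[
\delta_n\le(C/\sigma)^n\,\sigma\Big(\frac{\sigma^2\log s}{n^2}\Big)^{n-1}\le C_1^n\Big(\frac{\log s}{sn}\Big)^{n-1}\le\frac{(C_2h)^n}{n!}.\qedhere
\]
\end{proof}

\noindent\textbf{Proof of Theorem \ref{order}.}

\emph{Step 1: The upper bound in (i).}
The right side of \eqref{gaussup} is symmetric in the coordinates and has integral at most $C^n$. Its integral over $\mathcal C$ is therefore at most $C^n/n!$.

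\medskip\emph{Step 2: Proof of (ii).}
The $n!$ orderings of a fixed set have total density $1$. So one of them has $\delta_n\ge1/n!$ and one has $\delta_n\le1/n!$. This suffices when $s<2$, because then $h\asymp1$.

Let $s\ge2$ and $m=\lfloor n/5\rfloor$. Choose a subgroup $H$ of $\GG$ that is maximal among those of order at most $m$, and choose $g\notin H$. Put
\[
\mathcal B=\bigcup_{0\le j<\lfloor m/|H|\rfloor}g^jH.
\]
These cosets are distinct by the maximality of $H$. Thus $|\mathcal B|>m/2$, while $|\mathcal B\mathcal B^{-1}|\le2m$ and $|\mathcal B\mathcal B^{-1}\mathcal B\mathcal B^{-1}|\le4m<\ph$. The function $F=|\mathcal B|^{-1}\one_{\mathcal B}*\one_{\mathcal B^{-1}}$ takes values in $[0,1]$ and is supported on $\mathcal B\mathcal B^{-1}$. It satisfies $\sum_aF(a)=|\mathcal B|$, $\hat F\ge0$ and $\sum_\chi\hat F(\chi)=\ph$.

Choose $g'\notin\mathcal B\mathcal B^{-1}\mathcal B\mathcal B^{-1}$ and put $w(a)=F(a)-F(ag')$. The two terms have disjoint supports, whose union has at most $4m\le n$ elements. Enlarge this union to a set of $n$ classes and list them so that $w$ is nonincreasing. Since $\sum|w|=2|\mathcal B|\ge n/6$, Lemma~\ref{rare} applies and proves (ii).

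\medskip\emph{Step 3: Two identical smooth components of $X$.}
It remains to prove the lower bound in (i). We use the classical device of splitting a law into a smooth part and a remainder \cite{Num}. Fix a smooth radial function $\psi\ge0$ on $\mathbb C$, supported in $\{1<|z|<2\}$, with $\int\psi^2=1$. Let $\eta$ have density $\psi^2$, and put $\beta_T=(\frac14+4T^2)^{-1/2}$.

If $\gamma,\gamma'\in(T,2T]$, then $\alpha_\gamma,\alpha_{\gamma'}\in[\beta_T,2\beta_T]$. By the law of cosines, $\alpha_\gamma U_\gamma+\alpha_{\gamma'}U_{\gamma'}$ has planar density at least $(8\pi^2\beta_T^2)^{-1}$ on the annulus $\beta_T<|z|<2\beta_T$. So this sum can be generated by tossing a coin with an absolute success probability $p_0>0$. On success it is a copy of $\beta_T\eta$. On failure it has another rotation-invariant law, supported in $|z|\le\alpha_\gamma+\alpha_{\gamma'}$.

Let $K\ge T_0$ be a large absolute constant. Put $T_\chi=q^{1/10}$ if $\chi$ is exceptional, and $T_\chi=K$ otherwise. For each $\chi$ and each \emph{level} $T=2^jT_\chi$, $j\ge0$, pair off the ordinates in $(T,2T]$. By \eqref{count} there are at least $T\log q/300$ pairs. By Chernoff's bound, with probability at least $1-e^{-cT\log q}$ there are at least $2n_T$ successes, where $n_T=\lceil c_0T\log q\rceil$. Here $c$ and $c_0$ do not depend on $K$. If $K$ is large enough, then with probability at least $1/2$ this holds for all characters and levels at once. We condition on any such outcome of the coins.

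At each level of each character, assign $n_T$ of the successful pairs to a vector $W'$ and another $n_T$ to a vector $W''$. Then
\[
X=\mu+W+W'+W'',
\]
where $W$ collects all the remaining terms. The vectors $W,W',W''$ are independent and satisfy \eqref{sg}. Moreover, $W'$ and $W''$ have the same symmetric density $g$.

\medskip\emph{Step 4: The cost of a shift.}
Call $(v_\chi)$ a \emph{lift} of $w\in\RR^n$ if $\sum_\chi2\Re(\chi(a_i)v_\chi)=w_i$ for every $i$. The \emph{standard lift} $v_\chi=\overline{\hat w(\chi)}/(2\ph)$ satisfies
\begin{equation}\label{lift}
|v_\chi|\le\frac1{2\ph}\sum_i|w_i|,\qquad\sum_\chi|v_\chi|^2=\frac{\|w\|^2}{4\ph}.
\end{equation}
We claim that, for a small absolute $c_1>0$ and any lift $v$ of $w$,
\begin{equation}\label{aff}
\mathcal A(w):=\int\sqrt{g(z)g(z-w)}\,dz\ge e^{-CI(v)},\qquad
I(v)=\sum_\chi\frac{T_\chi|v_\chi|^2}{\log q}\exp\Big(\frac{|v_\chi|}{c_1\log q}\Big).
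\end{equation}
The quantity $\mathcal A(w)$ is the Hellinger affinity of $W'$ and $W'+w$. Affinity is multiplicative over independent coordinates, and it does not decrease under a measurable map. The affinity of $\eta$ and $\eta+b$ equals $1-\frac12\int(\psi-\psi(\cdot-b))^2$, which is at least $e^{-C|b|^2}$ for small $|b|$.

For each $\chi$ with $v_\chi\ne0$, let $J=\lceil|v_\chi|/(c_1\log q)\rceil$. At each of its first $J$ levels, translate each of the $n_T$ summands of $W'$ by $v_\chi/(Jn_T)$. Together these translations move $W'$ by $w$. In units of $\beta_T\ge1/(3T)$, each one has size at most $3c_1/c_0$, which is small if $c_1$ is. So level $T$ contributes a factor at least $\exp(-CT|v_\chi|^2/\log q)$. Summing over the first $J$ levels proves \eqref{aff}.

\medskip\emph{Step 5: Shifts of cost $O(n)$.}
Let $R=c_2h\sigma$, with $c_2$ a small absolute constant, and let $y\in[-R,R]^n$. We show that, on an event of probability at least $1/2$ that depends only on $W$, the vector $y-\mu-W$ has a lift with $I\ll n$. We have $I(v+v'+v'')\le I(3v)+I(3v')+I(3v'')$, so the three terms can be treated separately.

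For $y$ take the standard lift. Then $|v_\chi|\le nR/\ph\ll c_2\log(2+s)\log q$. If $c_2$ is small, the exponential factors in $I(3v)$ are at most $(2+s)^{1/2}$. By \eqref{lift}, the nonexceptional characters contribute $O(nh^2(2+s)^{1/2})=O(n)$. The exceptional ones contribute
\[
\ll q^{3/10}(2+s)^{1/2}\,\frac{n^2h^2}\ph\ll n\,\frac{q^{3/10}\sigma}\ph\ll n.
\]

For $-\mu$, suppose first that $n\ge\sqrt q$. Take $v_\chi=\frac12$ for the real nonprincipal characters and $v_\chi=0$ otherwise. Then $I(3v)\le q^{1/10+o(1)}\ll n$. If $n<\sqrt q$, the standard lift has $|v_\chi|\le1$ and $\sum|v_\chi|^2\le nq^{-1+o(1)}$, so again $I(3v)\ll n$.

For $-W$ take the standard lift. By \eqref{sg}, the real and imaginary parts of $v_\chi$ are sub-Gaussian with variance proxy $O(n\log q/\ph)$. Hence, with probability at least $1/2$,
\[
\max_\chi|v_\chi|\ll\sqrt{n/\ph}\,\log q\qquad\text{and}\qquad\sum_\chi|v_\chi|^2\ll n\log q.
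\]
On this event the exponential factors are bounded, and $I(3v)\ll n+q^{3/10}(n/\ph)\log q\ll n$.

\medskip\emph{Step 6: The lower bound in (i).}
Work on the event of Step 5. Let $y\in[-R,R]^n$ and $w=y-\mu-W$. By \eqref{aff}, $\mathcal A(w)\ge e^{-C_3n}$. By \eqref{sg}, there is a ball $\mathcal K$ of radius $O(\sigma\sqrt n)$ with $\PP(W'\notin\mathcal K)\le\frac14e^{-2C_3n}$. Its volume is at most $(C\sigma)^n$. Apply the Cauchy--Schwarz inequality on $\mathcal K$ and on its complement. Since $g$ is symmetric, this gives
\[
e^{-C_3n}\le\mathcal A(w)\le\sqrt{\operatorname{vol}(\mathcal K)\,(g*g)(w)}+\tfrac12e^{-C_3n}.
\]
Therefore $(g*g)(w)\ge(c/\sigma)^n$.

The quantity $(g*g)(y-\mu-W)$ is the conditional density of $X$ at $y$, given the coins and $W$. The good outcomes of the coins and of $W$ have joint probability at least $1/4$. The set $\mathcal C\cap[-R,R]^n$ has volume $(2R)^n/n!$. We conclude that
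\[
\delta_n\ge\frac14\Big(\frac c\sigma\Big)^n\frac{(2R)^n}{n!}\ge\frac{(c'h)^n}{n!}.
\]
This completes the proof. \hfill$\square$

\end{document}
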